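\documentclass[a4paper,10pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{defn}[theo]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E\,}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathbb X}
\newcommand{\F}{\mathcal F}
\newcommand{\Y}{\mathcal Y}
\newcommand{\tF}{\tilde F}
\newcommand{\dK}{\mathbf d_K}
\newcommand{\dW}{\mathbf d_W}
\newcommand{\ind}[1]{\mathbf 1(#1)}
\newcommand{\loc}[1]{\llbracket #1\rrbracket}
\newcommand{\DD}{D^{(2)}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\title{Optimal rates of normal approximation for Poisson polytopes in arbitrary convex bodies}
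\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be the volume or a face number of the convex hull of a homogeneous Poisson process in a convex body $K\subset\R^d$, and let $m$ be the expected number of vertices. We find the exact worst-case rate of normal approximation for these functionals. In both the Kolmogorov and the Wasserstein distance it is $m^{-1/2}$ for $d=3$, $m^{-1/2}\log m$ for $d=4$, and $m^{-1/(d-2)}$ for $d\ge5$. The constants depend only on $d$, and nothing is assumed about $\partial K$. For $d\geq 4$ the rate is attained by the circular cone. Thus the uniform Berry--Esseen bound known in the plane extends to dimension three and no further. The proof combines a Malliavin--Stein bound of Lyapunov type for localizing Poisson functionals with a Hardy inequality for averages over the caps of a convex body.
\end{abstract}

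\section{Introduction}

Let $\eta$ be a Poisson process of unit intensity in a convex body $K\subset\R^d$, and let $F$ be the volume or a face number of its convex hull. How close is $F$ to a normal variable when $K$ is large but otherwise arbitrary? In particular, if $N$ is standard normal and $\mathbf d$ is the Kolmogorov or Wasserstein distance, does the Berry--Esseen bound
\begin{equation}\label{BE}
\mathbf d\left(\frac{F-\E F}{\sqrt{\Var F}},N\right)\le \frac{C}{\sqrt{\Var F}}
\end{equation}
hold with a constant depending only on $d$?

Central limit theorems for random convex hulls go back to Groeneboom \cite{Gr}, who in 1988 treated discs and polygons. In higher dimensions the theory has developed around two classes of bodies. For smooth bodies of positive curvature, asymptotic normality is due to Reitzner \cite{Re}. Lachi\`eze-Rey, Schulte and Yukich \cite{LSY} later proved \eqref{BE} for such bodies, in the Kolmogorov distance and with a constant depending on $K$. For polytopes, B\'ar\'any and Reitzner \cite{BR1} obtained the same bound up to doubly logarithmic factors.

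General bodies were first treated by Pardon \cite{Pa}, who proved \eqref{BE} in the plane up to a squared logarithm. Th\"ale \cite{Th} has recently removed the logarithm. Both proofs depend on the cyclic order of the boundary, and \cite{Th} lists even the qualitative central limit theorem in dimensions $d\ge3$ as open.

We show that the answer depends on the dimension. Let $m$ be the volume of the wet part of $K$, which is of the same order as $\Var F$ and as the expected number of vertices. The left-hand side of \eqref{BE} is at most a constant multiple of
\begin{equation}\label{rate}
\rho_d(m):=\begin{cases} m^{-1/2}, & d=3,\\ m^{-1/2}\log m, & d=4,\\ m^{-1/(d-2)}, & d\ge5,\end{cases}
\end{equation}
and none of these rates can be improved. So \eqref{BE} is true for $d=3$ and false for every $d\ge4$.

The reason is that one point can see a large part of the hull. The typical effect $a(x)$ of inserting a point at $x$ is governed by the number of essentially different caps of unit volume which contain $x$. We prove that
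\begin{equation}\label{tail}
|\{x\in K: a(x)>T\}|\le C\, m\, T^{-2(d-1)/(d-2)}
\end{equation}
in every convex body, and that the circular cone attains this exponent. The exponent exceeds $3$ only when $d<4$.

We follow the scheme of Trauthwein and Yukich \cite{TY}, which builds on \cite{LPS,Tr}. They give the Poisson points birth times, insert the resulting covariance formula into Stein's method, and control the discontinuous test function by an estimate for Skorohod integrals. They then bound the difference operators through short-range quantities, whose influence decays in an unbounded time parameter. Here the short-range quantities live on caps, and the volume of the cap plays the part of time.

The scheme has to be changed in two places. First, \cite{TY} asks that the total interaction of a point with all others be bounded uniformly in the point. This fails in a cone. We replace it by a bound on the $L^2$ operator norm of the interaction kernel, and we replace the integrated fourth moments by a truncated third power of $a$ (Theorem \ref{thm:stein}). Second, we need geometry which supplies this operator bound as well as \eqref{tail}. Both come from a Hardy inequality for caps, proved by induction over slices (Theorem \ref{thm:hardy}).

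\section{Main results}

\noindent\textbf{Notation.} We write $|\cdot|$ for Lebesgue measure and for the Euclidean norm, and $\|\cdot\|_r$ for $L^r$ norms. The constants $c,C>0$, and those implied by $\lesssim$ and $\asymp$, depend only on the dimension and on the exponents in use. The exception is Section \ref{sec:stein}, where they depend only on the parameter $b$ of Theorem \ref{thm:stein}.

\smallskip
\noindent\textbf{Distances.} We put $\tF:=(F-\E F)/\sqrt{\Var F}$ and
\[
\dK(\tF,N):=\sup_{z\in\R}|\PP(\tF\le z)-\PP(N\le z)|,\qquad \dW(\tF,N):=\sup_{h\ 1\text{-Lipschitz}}|\E h(\tF)-\E h(N)|.
\]

\noindent\textbf{Difference operators.} For a function $F$ of a point process $\eta$, let $D_xF:=F(\eta+\delta_x)-F(\eta)$ and $\DD_{x,x'}F:=D_xD_{x'}F$.

\subsection{A Malliavin--Stein bound of Lyapunov type}

Let $\eta$ be a Poisson process on a space $\X$ with finite intensity measure $\nu$. Mark its points with independent uniform birth times in $[0,1]$, and let $\F_s$ be generated by the marked points born before time $s$. A random variable is \emph{local on} $B\subset\X$ if it is a function of the marked points in $B$.

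\begin{defn}(localization norm) For a random variable $W$ and $r\ge1$, let
\[
\loc{W}_r:=\inf\int \|Z_i\|_r\,(1+\nu(B_i))\,\pi(di).
\]
The infimum is over all $\sigma$-finite measures $\pi$ and all measurable families of variables $Z_i\ge0$, local on deterministic sets $B_i$, such that $|W|\le\int Z_i\,\pi(di)$ a.s.
\end{defn}

This quantity is subadditive, and it is monotone in $|W|$ and in $r$. Conditioning on $\F_s$ preserves locality. The inequalities of Minkowski, H\"older and Jensen therefore give
\begin{equation}\label{locprop}
\|W\|_r\le\loc W_r,\qquad \loc{WW'}_r\le\loc W_{2r}\loc{W'}_{2r},\qquad \loc{\E[W|\F_s]}_r\le\loc W_r .
\end{equation}

\begin{theo}\label{thm:stein}(normal approximation under an operator bound)
Let $F=F(\eta)$ be square integrable and let $m,b\ge1$. Suppose that $a:\X\to[0,\infty)$ and a symmetric kernel $\kappa:\X^2\to[0,1]$ satisfy the following conditions.
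\begin{enumerate}[(a)]
\item $\loc{D_xF}_8\le a(x)$ and $\loc{\DD_{x,x'}F}_8\le\kappa(x,x')\min(a(x),a(x'))$ almost everywhere.
\item The integral operator with kernel $\kappa$ has norm at most $b$ on $L^2(\nu)$.
\item $\int a^2\,d\nu\le bm$ and $\int\E\min(1,(D_xF)^2)\,\nu(dx)\ge m/b$.
\end{enumerate}
Then, with constants depending only on $b$, we have $\Var F\asymp m$ and
\[
\dK(\tF,N)+\dW(\tF,N)\lesssim \frac1{\sqrt m}+\frac1m\int a^2\min\Big(1,\frac a{\sqrt m}\Big)\,d\nu .
\]
\end{theo}

\subsection{A Hardy inequality for caps}

Let $K\subset\R^d$ be a convex body with support function $h_K$. For $y\in\R^d$ put
\[
\gamma_y(x):=h_K(y)-\langle x,y\rangle,\qquad C(y):=\{x\in K:\gamma_y(x)\le1\},\qquad V(y):=|C(y)|.
\]
The affine function $\gamma_y$ has minimum zero on $K$. The sets $C(y)$ are exactly the \emph{caps} of $K$, meaning its intersections of positive volume with closed half-spaces. The measure $V(y)\,dy$ on caps is affine invariant. For $f\ge0$ define
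\[
Af(y):=\frac1{V(y)}\int_{C(y)}f(x)\,dx .
\]
For $d\ge 2$, let $p_d:=2(d-1)/d$, and let $q_d:=2(d-1)/(d-2)\in(2,\infty]$ be the conjugate exponent.

\begin{theo}\label{thm:hardy}(averages over caps and overlap of caps)
\begin{enumerate}[(i)]
\item If $d\ge2$ and $p_d<p\le2$, then for all measurable $f\ge0$
\[
\int_{\R^d}(Af(y))^p\,V(y)^2\,dy\lesssim\int_Kf(x)^p\,dx .
\]
\item Let $d\ge3$ and $v>0$. Put $E_v:=\{y:v\le V(y)<2v\}$ and $n_v(x):=\int_{E_v}\ind{x\in C(y)}V(y)\,dy$. Then for all $T>0$
\[
|\{x\in K:n_v(x)>T\}|\lesssim T^{-q_d}\int_{E_v}V(y)^2\,dy .
\]
\end{enumerate}
\end{theo}

\subsection{Rates for Poisson polytopes}

Let $\eta$ be a Poisson process of unit intensity in $K$. We write $\Vol$ for the volume of $\conv\eta$ and $f_k$ for its number of $k$-faces, $0\le k\le d-1$. A hull of dimension $k$ counts as one $k$-face. The \emph{wet part} of $K$ is the union of its caps of volume at most one, and $m=m(K)$ denotes its volume. B\'ar\'any and Larman \cite{BL} proved that $m\gtrsim(\log|K|)^{d-1}$ once $|K|$ exceeds a constant depending on $d$.

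\begin{theo}\label{thm:main}(uniform rates of normal approximation)
For each $d\ge3$ there is a $v_d<\infty$ with the following property. For every convex body $K\subset\R^d$ with $|K|\ge v_d$ and every $F\in\{\Vol,f_0,\dots,f_{d-1}\}$, we have $\Var F\asymp\E f_0\asymp m$ and
\[
\dK(\tF,N)+\dW(\tF,N)\lesssim\rho_d(m).
\]
\end{theo}

\begin{theo}\label{thm:sharp}(optimality) Let $\mathbf d\in\{\dK,\dW\}$.
\begin{enumerate}[(i)]
\item If $d=3$, $|K|\ge v_3$ and $F\in\{f_0,f_1,f_2\}$, then $\mathbf d(\tF,N)\asymp m^{-1/2}$.
\item Let $d\ge4$, let $F\in\{\Vol,f_0\}$, and let $K$ be the cone
\[
K_H:=\{(s,w)\in\R\times\R^{d-1}:|w|\le s\le H\}.
\]
For all sufficiently large $H$ we have $m\asymp H^{d-2}$ and $\mathbf d(\tF,N)\asymp\rho_d(m)$.
\end{enumerate}
\end{theo}

A fixed body $K$ with intensity $\lambda$ corresponds to $\lambda^{1/d}K$ with unit intensity. For a fixed circular cone the exact rate is thus $\lambda^{-1/4}\log\lambda$ when $d=4$, and $\lambda^{-1/d}$ when $d\ge5$.

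\subsection{Comparison with the literature}

\begin{enumerate}[(i)]
\item \textbf{Random polytopes.} The closest results are the planar theorems of \cite{Pa,Th}. For $d=3$, Theorem \ref{thm:main} also removes the doubly logarithmic factors in \cite{BR1}, and the dependence of the constants on $K$ in \cite{BR1,LSY}. For $d\ge4$, those two papers show that smooth bodies and polytopes converge faster than the worst case. The lower bound on the variance is due to \cite{BR2}. We do not treat samples of fixed size.

\item \textbf{Second-order Poincar\'e inequalities.} The Kolmogorov bounds in \cite{LPS,TY} contain the term $(\int\E(D_x\tF)^4dx)^{1/2}$. For the volume in the cone, Lemma \ref{lem:cone} shows that this term is at least of order $(m^{-1}\log m)^{1/2}$ when $d=3$, and $m^{-1/(2d-4)}$ when $d\ge4$. Hence those bounds cannot give \eqref{rate}. The error in Theorem \ref{thm:stein} has the form of Feller's bound for independent summands \cite{Fe}.

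\item \textbf{Operators on convex sets.} For $d=1$, Theorem \ref{thm:hardy}(i) is Hardy's inequality. Related operators, including an analogue of the Hilbert matrix for convex sets, are studied by Bampouras and Perfekt \cite{BP}. We claim no priority for the case $p=2$. The rates \eqref{rate} depend on the full range $p>p_d$ and on the endpoint estimate (ii).

\item \textbf{Other borrowed ideas.} Lemma \ref{lem:var} is a form of the reverse Poincar\'e inequality of Schulte and Trapp \cite{ST}. Lemma \ref{lem:conc} adapts the concentration inequality approach of Chen and Shao \cite{CS}. Lemma \ref{lem:dudley} uses Dudley's projection argument \cite{Du}; see \cite{AFM} for a discrete version. The endpoint summation in Section \ref{sec:hardy} is Bourgain's \cite{Bo}. The local construction in Lemma \ref{lem:nondeg} is modelled on \cite{Re,BR2}. The lower bounds are in the spirit of Hall and Barbour \cite{HB}.
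\end{enumerate}

\section{Proof of Theorem \ref{thm:stein}}\label{sec:stein}

We use two known results. Let $D_{(x,s)}$ be the difference operator which adds the point $x$ with birth time $s$. For square integrable functions $Y,Y'$ of the marked process, Last and Penrose \cite{LP} proved that
\begin{equation}\label{cov}
\Cov(Y,Y')=\int_\X\int_0^1\E\big[\E[D_{(x,s)}Y|\F_s]\;\E[D_{(x,s)}Y'|\F_s]\big]\,ds\,\nu(dx).
\end{equation}
This implies the Poincar\'e inequality $\Var F\le\E\int(D_xF)^2\nu(dx)$. We extend $\Cov$ bilinearly to complex variables.

The second result is \cite[Proposition 3.2]{TY}, a consequence of the isometry for Skorohod integrals \cite[Theorem 5]{La}. If $G=G(\eta)$ satisfies $|G|\le c_G$ and $h_x=h(\eta,x)$ is $\PP\otimes\nu$-integrable, then
\begin{equation}\label{sko}
\Big|\E\int h_x\,D_xG\,\nu(dx)\Big|\le c_G\Big(\E\int h_x^2\,\nu(dx)+\E\iint(D_{x'}h_x)^2\,\nu(dx)\nu(dx')\Big)^{1/2}.
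\end{equation}

For the rest of this section we assume the hypotheses of Theorem \ref{thm:stein}. They give
\begin{equation}\label{energy}
\begin{gathered}
\frac mb\le\E\int(D_xF)^2\,d\nu\le bm,\\
\E\iint(\DD_{x,x'}F)^2\,d\nu^2\le\iint\kappa(x,x')a(x)a(x')\,d\nu^2\le b^2m .
\end{gathered}
\end{equation}

\begin{lemm}\label{lem:var}(order of the variance) We have $\sigma^2:=\Var F\asymp m$.
\end{lemm}

\begin{proof}
Let $w_j$ be the variance of the $j$th Wiener--It\^o chaos of $F$, so that $\sigma^2=\sum_{j\ge1}w_j$. The two expectations in \eqref{energy} equal $\sum jw_j$ and $\sum j(j-1)w_j$. Hence $\sigma^2\le bm$. By the Cauchy--Schwarz inequality, $(m/b)^2\le\sigma^2\sum j^2w_j\le\sigma^2(b+b^2)m$.
\end{proof}

\begin{lemm}\label{lem:conc}(weighted concentration inequality) For all $z\in\R$ and all $W$,
\[
\E\big[|W|\,\ind{|F-z|\le1}\big]\lesssim m^{-1/2}\loc W_2 .
\]
\end{lemm}

\begin{proof}
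It suffices to prove the bound $Cm^{-1/2}\|Z\|_2(1+\nu(B))$ when $|W|$ is replaced by a variable $Z\ge0$ which is local on $B$. This is trivial if $\nu(B)\ge m/(2b)$, so assume the opposite.

Let $h_x$ be $D_xF$ clipped to $[-1,1]$, and let $G$ be $F-z$ clipped to $[-2,2]$. Put $Q:=\int_{\X\setminus B}h_x^2\,\nu(dx)$. By (c), $\E Q\ge m/(2b)$. Since $|D_{x'}(h_x^2)|\le2|\DD_{x,x'}F|$, the Poincar\'e and Minkowski inequalities give
\[
\Var Q\le4\int\Big(\int\kappa(x,x')a(x)\,\nu(dx)\Big)^2\nu(dx')\le4b^3m .
\]
Thus $\PP(Q<m/(4b))\lesssim1/m$.

The product $h_xD_xG$ is always non-negative, and it is at least $h_x^2$ when $|F-z|\le1$. Condition on the marked points in $B$ and apply \eqref{sko} on $\X\setminus B$. Then multiply by $Z$ and take expectations. As $|D_{x'}h_x|\le|\DD_{x,x'}F|$, the Cauchy--Schwarz inequality and \eqref{energy} yield
\[
\E[ZQ\,\ind{|F-z|\le1}]\lesssim\sqrt m\,\|Z\|_2 .
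\]
Therefore
\[
\E[Z\,\ind{|F-z|\le1}]\le\frac{4b}m\,\E[ZQ\,\ind{|F-z|\le1}]+\|Z\|_2\,\PP\Big(Q<\frac m{4b}\Big)^{1/2}\lesssim\frac{\|Z\|_2}{\sqrt m}.\qedhere
\]
\end{proof}

Put $\alpha:=a/\sigma$, $\phi:=\alpha\min(1,\alpha)^{1/2}$ and $U_{x,s}:=\E[D_x\tF|\F_s]$. Define
\[
\Lambda:=\int\phi^2\,d\nu,\qquad
\mathcal E:=\iint\kappa(x,x')\,\alpha(x)\min(1,\alpha(x'))\min(\alpha(x),\alpha(x'))\,d\nu^2 .
\]
By Lemma \ref{lem:var}, it remains to bound both distances by $C(\sigma^{-1}+\Lambda)$.

For $u,u'>0$, the number $\min(1,u')\min(1,u/u')$ is bounded by both $\min(1,u)$ and $\min(1,u')$, and hence by their geometric mean. Consequently
\begin{equation}\label{geomean}
\alpha(x)\min(1,\alpha(x'))\min(\alpha(x),\alpha(x'))\le\phi(x)\phi(x'),
\end{equation}
and (b) gives $\mathcal E\le b\Lambda$.

\begin{lemm}\label{lem:decouple}(decoupling)
Let $G=G(\eta)$ be bounded, and suppose that
\begin{equation}\label{hypG}
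\E[|D_{x}G|\,|W|]\le C\min(1,\alpha(x))\loc W_4\qquad\text{for a.e.\ $x$ and all $W$}.
\end{equation}
Let $g:\R\to\mathbb C$ be $1$-Lipschitz with $g(0)=0$. Then
\[
\int_\X\int_0^1\big|\Cov\big(G,\,g(D_x\tF)U_{x,s}\big)\big|\,ds\,\nu(dx)\lesssim\mathcal E .
\]
\end{lemm}

\begin{proof}
Let $Y:=g(D_x\tF)U_{x,s}$ and $S:=|\DD_{x,x'}\tF|$. We have $D_{(x',s')}U_{x,s}=\ind{s'<s}\E[\DD_{x,x'}\tF|\F_s]$. The product rule for differences gives
\[
|D_{(x',s')}Y|\le S\,|U_{x,s}|+(|D_x\tF|+S)\,\E[S|\F_s].
\]
By (a) and \eqref{locprop}, the variable $W:=\E[D_{(x',s')}Y|\F_{s'}]$ satisfies
\[
\loc W_4\le3\kappa(x,x')\,\alpha(x)\min(\alpha(x),\alpha(x')).
\]
By \eqref{cov}, $\Cov(G,Y)=\iint\E[D_{x'}G\cdot W]\,ds'\,\nu(dx')$. Now apply \eqref{hypG} and integrate over $(x,s)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stein}]
Given a test function $h$, let $f$ be the bounded solution of Stein's equation $f'(w)-wf(w)=h(w)-\E h(N)$. Put
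\[
\omega_x:=\sup_{|u|\le|D_x\tF|}|f'(\tF+u)-f'(\tF)| .
\]

\noindent\textbf{Step 1.} We show, for the two families of test functions that we need, that
\begin{equation}\label{omega}
\E[\omega_x|W|]\lesssim\min(1,\alpha(x))\loc W_4 .
\end{equation}
The bounds on $f$ used below are those of \cite[Lemma 2.4]{CGS}. If $h$ is $1$-Lipschitz, then $|f'|\le1$ and $f'$ is $2$-Lipschitz. Thus $\omega_x\le2\min(1,|D_x\tF|)$, and \eqref{omega} follows.

For the Kolmogorov distance, let $h$ equal $1$ on $(-\infty,z]$, equal $0$ on $[z+1/\sigma,\infty)$, and be linear in between. Then $\dK(\tF,N)\le\sigma^{-1}+\sup_z|\E h(\tF)-\E h(N)|$. Now $|f|,|f'|\le2$, so $\omega_x\le4$. Stein's equation also gives
\[
\omega_x\le2(1+|\tF|)|D_x\tF|+\sigma\int_\R\ind{|u|\le|D_x\tF|}\,\ind{z\le\tF+u\le z+1/\sigma}\,du .
\]
By H\"older's inequality, the first term contributes at most $4\alpha(x)\|W\|_4$ to $\E[\omega_x|W|]$. In the second term we bound the first indicator by either $1$ or $(D_x\tF)^2/u^2$, and we apply Lemma \ref{lem:conc} for each $u$. The contribution is at most a constant times
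\[
\int_\R\min\big(\loc W_2,\,u^{-2}\loc{W(D_x\tF)^2}_2\big)\,du\le\loc W_4\int_\R\min\Big(1,\frac{\alpha(x)^2}{u^2}\Big)du=4\alpha(x)\loc W_4 .
\]
This proves \eqref{omega}.

\smallskip
\noindent\textbf{Step 2.} By \eqref{cov}, $\E[\tF f(\tF)]=\iint\E[D_xf(\tF)\,U_{x,s}]$ and $1=\iint\E[D_x\tF\,U_{x,s}]$, where the integrals are with respect to $ds\,\nu(dx)$. Hence
\[
\E[\tF f(\tF)-f'(\tF)]=\iint\E\big[(D_xf(\tF)-f'(\tF)D_x\tF)\,U_{x,s}\big]+\iint\Cov\big(f'(\tF),D_x\tF\,U_{x,s}\big).
\]
By \eqref{omega} and \eqref{locprop}, the first integrand has modulus at most $\E[\omega_x|D_x\tF\,U_{x,s}|]\lesssim\phi(x)^2$. Since $|D_xf'(\tF)|\le\omega_x$, Lemma \ref{lem:decouple} bounds the second integral by $C\mathcal E\lesssim\Lambda$. Thus $|\E h(\tF)-\E h(N)|\lesssim\Lambda$ for both families.
\end{proof}

\section{Proof of Theorem \ref{thm:hardy}}\label{sec:hardy}

We slice $K$ by parallel hyperplanes and apply the inequality in each slice. A slice which meets a cap at relative distance $1/R$ from its end can be shared by about $R^{(d-2)/2}$ different caps. On the other hand, such slices fill only a fraction $1/R$ of the length of the cap. These two effects balance at $p=p_d$.

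\subsection{Neighbouring caps}

In this subsection $d\ge1$. If $o\in K$ is a zero of $\gamma_y$ and $\lambda\ge1$, then
\begin{equation}\label{dilate}
C(y)\subset C(y/\lambda)\subset o+\lambda(C(y)-o).
\end{equation}
For a convex body $L$, put $\osc_L(y):=h_L(y)+h_L(-y)$. By John's theorem, some affine image of $L$ lies between the balls $B(0,1)$ and $B(0,d)$. It follows that
\begin{equation}\label{mahler}
|\{y:\osc_L(y)\le1\}|\asymp1/|L| .
\end{equation}
Write $y\sim z$ if $\frac12(1+\gamma_y)\le1+\gamma_z\le2(1+\gamma_y)$ on $K$. This relation is symmetric.

\begin{lemm}\label{lem:nbr}(neighbours of a cap)
If $y\sim z$, then $C(y)\subset C(z/3)$ and $V(y)\le3^dV(z)$. Moreover, $|\{z:z\sim y\}|\asymp1/V(y)$.
\end{lemm}

\begin{proof}
If $y\sim z$, then $0\le\gamma_z\le3$ on $C(y)$. With \eqref{dilate} this gives the first assertion, and with \eqref{mahler} it gives the upper bound in the second.

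For the lower bound it suffices, by \eqref{mahler}, to show that $\osc_{C(y)}(z-y)\le\frac12$ implies $z\sim y$. Let $o\in K$ be a zero of $\gamma_y$. For $x\in K$, \eqref{dilate} gives $|\langle z-y,x-o\rangle|\le\frac12(1+\gamma_y(x))$. Hence
\[
0\le\gamma_z(o)=\max_{x\in K}\big(\langle z-y,x-o\rangle-\gamma_y(x)\big)\le\tfrac12 .
\]
The claim now follows from $\gamma_z(x)=\gamma_z(o)+\gamma_y(x)-\langle z-y,x-o\rangle$.
\end{proof}

For $R\ge2$, let $\Phi_1(R):=\log R$, and let $\Phi_n(R):=R^{(n-1)/2}$ when $n\ge2$.

\begin{lemm}\label{lem:dudley}(caps of relative width at least $1/R$)
Let $L\subset\R^n$ be a convex body with cap volumes $V_L$. For $R\ge2$,
\[
\int\ind{\osc_L(y)\le R}\,V_L(y)\,dy\lesssim\Phi_n(R).
\]
\end{lemm}

\begin{proof}
The integral is affine invariant, so assume $B(0,1)\subset L\subset B(0,n)$. Then only $|y|\le R$ contributes, and the range $|y|\le2$ contributes $O(1)$.

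Let $0<w<\frac12$, let $\theta$ be a unit vector, and let $x$ lie in the cap of $L$ with parameter $\theta/w$. Put $z:=x+\theta$, and let $\pi(z)$ be the point of $L$ nearest to $z$. Then $|z-\pi(z)|\le1$ and $\langle z-\pi(z),\theta\rangle\ge1-w$. Hence
\[
1-w\le\dist(z,L)\le1,\qquad|\theta-(z-\pi(z))|^2\le2w .
\]
By Steiner's formula, the first condition confines $z$ to a set of volume $O(w)$. Given $z$, the second confines $\theta$ to a set of spherical measure $O(w^{(n-1)/2})$. The map $(x,\theta)\mapsto(z,\theta)$ preserves measure, so $\int V_L(\theta/w)\,d\theta\lesssim w^{(n+1)/2}$. In polar coordinates, the range $2<|y|\le R$ therefore contributes at most $C\int_2^Ru^{(n-3)/2}du\lesssim\Phi_n(R)$.
\end{proof}

\subsection{Caps which share a slice}

Let $d\ge2$, and write $x=(x_1,\hat x)$ and $y=(y_1,\hat y)$ in $\R\times\R^{d-1}$. When $r$ is interior to the projection of $K$ onto the first axis, the slice $K_r:=\{\hat x:(r,\hat x)\in K\}$ is a convex body in $\R^{d-1}$. We denote the objects attached to it by $\gamma^r$, $C^r$, $V^r$, $A^r$ and $\sim_r$.

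Let $I(y)$ be the projection of $C(y)$ onto the first axis, and let $t(y)$ be its length. For $r\in\inte I(y)$, put $R(y,r):=t(y)/\dist(r,\partial I(y))\ge2$. For such $r$ we have
\begin{equation}\label{split}
\gamma_y(r,\hat x)=\gamma^r_{\hat y}(\hat x)+e(y,r),\qquad e(y,r):=h_K(y)-ry_1-h_{K_r}(\hat y)\in[0,1],
\end{equation}
because $e(y,r)$ is the minimum of $\gamma_y$ on the slice. In particular, the slice of $C(y)$ at $r$ is contained in $C^r(\hat y)$.

\begin{lemm}\label{lem:count}(counting lemma)
Fix $r$, $w\in\R^{d-1}$ and $R\ge2$. Let
\[
\Y:=\{y:\ r\in\inte I(y),\ R(y,r)\le R,\ \hat y\sim_rw\},
\]
and for $t\in2^{\mathbb Z}$ let $\Y_t:=\{y\in\Y:t\le t(y)<2t\}$. Then $\Y_t$ is non-empty for at most $C\log R$ values of $t$, and
\begin{equation}\label{count}
|\Y_t|\lesssim\frac1{tV^r(w)},\qquad\int_{\Y_t}V(y)\,dy\lesssim\Phi_{d-1}(R).
\end{equation}
\end{lemm}

\begin{proof}
\textbf{Step 1.} Let $y,z\in\Y$. By \eqref{split}, on the slice at $r$ we have
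\[
\gamma_z\le1+\gamma_{\hat z}^r\le4(1+\gamma^r_{\hat y})\le4(1+\gamma_y).
\]
Put $s:=t(y)/R$. Given $x\in K$, choose $x^*\in C(y)$ with $|x^*_1-r|=s$ and with $r$ between $x_1$ and $x_1^*$. If $\theta:=s/(s+|x_1-r|)$, then $\theta x+(1-\theta)x^*$ lies in the slice at $r$. Since $\gamma_z(x^*)\ge0$ and $\gamma_y(x^*)\le1$, we obtain $\theta\gamma_z(x)\le4(2+\theta\gamma_y(x))$. That is,
\begin{equation}\label{compare}
\gamma_z(x)\le4\gamma_y(x)+8+\frac{8R\,|x_1-r|}{t(y)},\qquad x\in K.
\end{equation}
In particular $\gamma_z\le14R$ on $C(y)$, so $t(y)\le14R\,t(z)$ by \eqref{dilate}. This proves the first assertion.

\smallskip
\noindent\textbf{Step 2.} For $y\in\Y_t$, the interval $I(y)$ contains $r+t/2$ or $r-t/2$. By symmetry it suffices to treat the set $\Y_t^+$ of those $y\in\Y_t$ with $r+t/2\in I(y)$. Put $r':=r+t/4$. The inequality $|e(y,r')-e(y,r)|\le1$ shows that, once $\hat y$ is given, $y_1$ lies in an interval of length $8/t$. Lemma \ref{lem:nbr} for $K_r$ now gives the first bound in \eqref{count}.

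\smallskip
\noindent\textbf{Step 3.} For $y\in\Y_t^+$, the point $r'$ is at distance at least $t(y)/8$ from both ends of $I(y)$. By convexity, no slice of $C(y)$ has more than $8^{d-1}$ times the volume of its slice at $r'$. Hence $V(y)\lesssim tV^{r'}(\hat y)$.

By \eqref{compare} and \eqref{split},
\[
\gamma^{r'}_{\hat z}\le4\gamma^{r'}_{\hat y}+8R\quad\text{on }K_{r'},\qquad\text{for all }y,z\in\Y^+_t .
\]
Fix $z\in\Y_t^+$ and put $L:=\{\hat x\in K_{r'}:\gamma^{r'}_{\hat z}(\hat x)\le10R\}$. For every $y\in\Y_t^+$, the last display gives $C^{r'}(\hat y)\subset L$, and so $V^{r'}(\hat y)=V_L(\hat y)$. With $y$ and $z$ exchanged, it gives $\osc_L(\hat y)\le48R$. Integrating first over $y_1$ as in Step 2, we find
\[
\int_{\Y_t^+}V(y)\,dy\lesssim\int\ind{\osc_L(\hat y)\le48R}\,V_L(\hat y)\,d\hat y .
\]
Lemma \ref{lem:dudley} completes the proof.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem \ref{thm:hardy}]
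Put $p_1:=1$. For $d=1$ and $p>1$, assertion (i) holds: on $|y|\le1/|K|$ use Jensen's inequality, and on the two remaining half-lines substitute $t=1/|y|$ and use Hardy's inequality.

Let $d\ge2$, assume (i) in dimension $d-1$, and let $p_{d-1}<p\le2$. Write $A=\sum_RA_R$, where $R\in\{2,4,8,\dots\}$ and
\[
A_Rf(y):=\frac1{V(y)}\int_{C(y)}f(x)\,\ind{R\le R(y,x_1)<2R}\,dx .
\]

\noindent\textbf{Step 1.} Let $f_r:=f(r,\cdot)$. The set of $r$ with $R(y,r)\ge R$ has length $2t(y)/R$. By \eqref{split} and H\"older's inequality,
\[
(A_Rf(y))^pV(y)^2\le V(y)^{2-p}\Big(\frac{2t(y)}R\Big)^{p-1}\int_{I(y)}\ind{R(y,r)\le2R}\big(V^r(\hat y)A^rf_r(\hat y)\big)^p\,dr .
\]
Lemma \ref{lem:nbr} for $K_r$, together with \eqref{dilate}, gives
\[
\big(V^r(\hat y)A^rf_r(\hat y)\big)^p\lesssim\int\ind{w\sim_r\hat y}\,V^r(w)^{p+1}\big(A^rf_r(w/3)\big)^p\,dw .
\]
By Fubini's theorem we obtain, for any measurable $E\subset\R^d$,
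\begin{equation}\label{fub}
\int_E(A_Rf)^pV^2\,dy\lesssim R^{1-p}\iint J(r,w)\,\big(A^rf_r(w/3)\big)^p\,V^r(w)^2\,dw\,dr ,
\end{equation}
where
\[
J(r,w):=\sum_{t\in2^{\mathbb Z}}\int_{E\cap\Y_t}V(y)^{2-p}\,\big(tV^r(w)\big)^{p-1}\,dy
\]
and the sets $\Y_t$ are those of Lemma \ref{lem:count} with $2R$ in place of $R$. Since $V^r(w)\le V^r(w/3)$, the induction hypothesis bounds the double integral in \eqref{fub} by $C(\sup J)\int f^p$.

\smallskip
\noindent\textbf{Step 2.} Take $E=\R^d$ and write $\Phi:=\Phi_{d-1}(R)$. By H\"older's inequality and \eqref{count}, each term of $J$ is at most $C\Phi^{2-p}$. There are at most $C\log R$ non-zero terms. Since $1-p+(2-p)(d-2)/2=d-1-pd/2$, we get
\[
\int(A_Rf)^pV^2\,dy\lesssim R^{d-1-pd/2}(\log R)^2\int f^p .
\]
The power of $R$ is negative when $p>p_d$, and $p_d\ge p_{d-1}$. Summing over $R$ by Minkowski's inequality proves (i).

\smallskip
\noindent\textbf{Step 3.} Now let $d\ge3$, $p_{d-1}<p<2$ and $E=E_v$. Put $\lambda_t:=v/(tV^r(w))$. By \eqref{count}, $v|E_v\cap\Y_t|\lesssim\min(\lambda_t,\Phi)$. The numbers $\lambda_t$ form a geometric sequence and $1<p<2$, so
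\[
J(r,w)\lesssim\sum_t\lambda_t^{1-p}\min(\lambda_t,\Phi)\lesssim\Phi^{2-p}.
\]
Thus the logarithms disappear:
\[
\int_{E_v}(A_Rf)^pV^2\,dy\lesssim R^{d-1-pd/2}\int f^p .
\]

Write $n_v=\sum_Rn_{v,R}$, where $n_{v,R}$ is defined by $\int fn_{v,R}\,dx=\int_{E_v}A_Rf\,V^2dy$. Put $M:=\int_{E_v}V^2dy$. By duality, for $2<q<q_{d-1}$,
\[
\int n_{v,R}^q\,dx\lesssim M\,R^{q(d-2)/2-(d-1)}=M\,\big(R^{(d-2)/2}\big)^{q-q_d}.
\]
Fix $2<q_-<q_d<q_+<q_{d-1}$. Let $n'$ be the sum of the $n_{v,R}$ with $R^{(d-2)/2}\le T$, and let $n''$ be the sum of the others. Summing geometric series in $L^{q_+}$ and in $L^{q_-}$ gives
\[
\int(n')^{q_+}\lesssim MT^{q_+-q_d},\qquad\int(n'')^{q_-}\lesssim MT^{q_--q_d}.
\]
Markov's inequality at level $T/2$, applied to each part, proves (ii).
\end{proof}

\section{Proof of the upper bounds for Poisson polytopes}\label{sec:upper}

We check the hypotheses of Theorem \ref{thm:stein} with $\X=K$. Choose $v_d\ge3^d+1$ so large that $|K|\ge v_d$ implies $m\ge2$. Throughout, $F\in\{\Vol,f_0,\dots,f_{d-1}\}$.

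\begin{lemm}\label{lem:wet}(caps and the wet part)
We have $|\{y:V(y)\ge3^{-d}\}|\lesssim m\lesssim|E^*|$, where $E^*:=\{y:3^{-d}\le V(y)\le3^d\}$.
\end{lemm}

\begin{proof}
Let $f$ be the indicator of the wet part. Each $C(y)$ contains a cap of volume $\min(1,V(y))$, so $V\cdot Af\ge\min(1,V)$. Theorem \ref{thm:hardy}(i) with $p=2$ gives the first bound.

Each point $x$ of the wet part lies in a cap $C(z)$ with $V(z)=1$. By Lemma \ref{lem:nbr}, the set of $y\in E^*$ with $x\in C(y/3)$ has measure at least $c$. Hence $m\lesssim\int_{E^*}V(y/3)\,dy\lesssim|E^*|$.
\end{proof}

With $c_0:=18^{-d}/64$ and a large constant $C_0=C_0(d)$, define
\begin{gather*}
k(x,x'):=\int\ind{V(y)\ge3^{-d}}\,\ind{x,x'\in C(y)}\,e^{-c_0V(y)}\,V(y)\,dy,\\
a(x):=C_0k(x,x),\qquad\kappa(x,x'):=\min(1,C_0k(x,x')).
\end{gather*}

\begin{lemm}\label{lem:diff}(localization of the difference operators)
Condition (a) of Theorem \ref{thm:stein} holds for these $a$ and $\kappa$.
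\end{lemm}

\begin{proof}
Fix distinct $x,x'\in\inte K$. Almost surely $\eta\cup\{x,x'\}$ lies in $\inte K$ and is in general position. Call $y$ \emph{active} if either $y\in E^*$, or $V(y)>3^d$ and $\eta\cap C(y)=\emptyset$. Put
\begin{gather*}
Z_y:=\ind{y\text{ active}}\,(1+V(y))\,\big(2+\eta(C(y/18))\big)^d,\\
\Theta(x,x'):=\int Z_y\,\ind{x,x'\in C(y/18)}\,V(y)\,dy .
\end{gather*}
The variable $Z_y$ is local on $C(y/18)$, a set of volume at most $18^dV(y)$. By the Cauchy--Schwarz inequality,
\[
\|Z_y\|_{16}\lesssim\ind{V(y)\ge3^{-d}}\,(1+V(y))^{d+1}e^{-V(y)/32}.
\]
After rescaling the variable of integration by $18$, we obtain
\begin{equation}\label{theta}
\loc{\Theta(x,x')}_{16}\lesssim k(x,x'),\qquad\loc{\Theta(x,x)}_{16}\lesssim k(x,x).
\end{equation}

\noindent\textbf{Step 1.} Call a non-empty finite set $S\subset\inte K$ \emph{exposed} if it lies in a closed half-space whose interior misses $\eta$. We claim that every exposed set satisfies
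\begin{equation}\label{exposed}
\int\ind{y\text{ active}}\,\ind{S\subset C(y/9)}\,V(y)\,dy\gtrsim1 .
\end{equation}
Shrink the half-space until its boundary meets $S$. It then has the form $\{\gamma_{y_0}\le1\}$. If $V(4y_0)\ge1$, put $z:=4y_0$. Otherwise put $z:=\theta y_0$, with $\theta\in(0,4)$ chosen so that $V(z)=1$.

Let $y\sim z$. In the first case, $V(y)\ge3^{-d}$ and the cap $C(y)\subset\{\gamma_{y_0}\le3/4\}$ misses $\eta$. In the second case, $y\in E^*$. So $y$ is active. Also $\gamma_z\le4$ on $S$, whence $\gamma_y\le9$ on $S$. Lemma \ref{lem:nbr} now gives \eqref{exposed}.

\smallskip
\noindent\textbf{Step 2.} Let $\chi$ be $\eta$ or $\eta\cup\{x'\}$. By general position, a set of at most $d$ points of $\chi$ spans a face of $\conv\chi$ exactly when some non-constant affine function vanishes on it and is non-negative on $\chi$. Therefore, if inserting $x$ creates the face $S\cup\{x\}$ or destroys the face $S$, then $S\cup\{x\}$ is exposed. Up to a null set, the added volume is covered by simplices $\conv(S\cup\{x\})$ with $S\cup\{x\}$ exposed. Thus
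\[
|D_xF(\chi)|\le\sum_{S\subset\chi,\ \#S\le d}\ind{S\cup\{x\}\text{ exposed}}\,\big(1+|\conv(S\cup\{x\})|\big).
\]
Insert \eqref{exposed} into each term. The cap $C(y/9)$ has volume at most $9^dV(y)$, and it contains at most $(2+\eta(C(y/9)))^d$ of the sets $S$. It follows that
\begin{equation}\label{first}
|D_xF|+|\DD_{x,x'}F|\lesssim\Theta(x,x).
\end{equation}

\noindent\textbf{Step 3.} Let $\bar x:=(x+x')/2$. We show that $\DD_{x,x'}F=0$ whenever $\bar x\in\inte\conv\eta$.

For $w\in\R^d$, let $\Sigma$ be the set of unit vectors $\theta$ with $\langle\theta,\cdot-w\rangle\ge0$ on $\eta$. It is empty exactly when $w\in\inte\conv\eta$. It is the trace on the sphere of a convex cone containing no line, so it is connected. Its two closed subsets on which $\langle\theta,x-w\rangle\ge0$, respectively $\langle\theta,x'-w\rangle\ge0$, cover $\Sigma$, because $\bar x\in\conv\eta$. If both are non-empty, they must therefore intersect. This says that
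\[
\DD_{x,x'}\,\ind{w\notin\inte\conv\eta}=0 .
\]
Integrating over $w$ settles the volume. Taking for $w$ the centroid of a set $S\subset\eta$ shows that such sets contribute nothing to the second difference of a face number. Finally, if a non-constant affine function $\ell$ is non-negative on $\eta$ and vanishes at $x$, then $\ell(x')=2\ell(\bar x)>0$. So inserting $x'$ does not change the faces containing $x$, and vice versa. This proves the claim.

If $\bar x\notin\inte\conv\eta$, then $\{\bar x\}$ is exposed. Since $\gamma_y\ge0$ on $K$, the relation $\bar x\in C(y/9)$ implies $x,x'\in C(y/18)$. By \eqref{exposed},
\[
\ind{\DD_{x,x'}F\ne0}\le\min\big(1,C\Theta(x,x')\big).
\]
We combine this with \eqref{first}, \eqref{theta}, \eqref{locprop} and the symmetry in $x$ and $x'$. This gives (a) when $C_0$ is large enough.
\end{proof}

\begin{lemm}\label{lem:nondeg}(non-degeneracy)
We have $\int_K\E\min(1,(D_xF)^2)\,dx\gtrsim m$.
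\end{lemm}

\begin{proof}
Let $G:=\{x:\PP(D_xF\ge c_1)\ge c_1\}$, with $c_1=c_1(d)>0$ small. It suffices to show that $|G\cap C(y)|\gtrsim1$ for every $y\in E^*$. Indeed, Theorem \ref{thm:hardy}(i) for the indicator of $G$, together with Lemma \ref{lem:wet}, then gives $|G|\gtrsim|E^*|\gtrsim m$.

Fix $y\in E^*$. After an affine map with determinant of order one, we have $B(0,1)\subset C(y)\subset B(0,d)$ and $\gamma_y(u)=\gamma_y(0)+gu_d$ with $g>0$. Since $0\le\gamma_y\le1$ on $B(0,1)$, we have $g\le\frac12$ and $\gamma_y(0)+g\le1$. Every $u\in K\setminus C(y)$ therefore satisfies $u_d>1$. By \eqref{dilate}, it also satisfies $|u|\le d+2d\gamma_y(u)\le4du_d$.

Take a regular $(d-1)$-simplex of circumradius $\frac14$ in the hyperplane $\{u_d=1/(32d^2)\}$, centred on the last axis. Every segment from $0$ to the set $\{u_d\ge1,\ |u|\le4du_d\}$ crosses this hyperplane within $1/(8d)$ of the axis, which is less than half the inradius of the simplex. Hence there is an $\varepsilon=\varepsilon(d)\in(0,\frac14)$ with the following property. If $|x|\le\varepsilon$, and if $S$ consists of one point within $\varepsilon$ of each vertex, then $|\conv(S\cup\{x\})|\ge c$ and every segment from $x$ to $K\setminus C(y)$ crosses the relative interior of $\conv S$.

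With probability at least $c$, the set $\eta\cap C(y)$ is such a set $S$ and $\eta\setminus C(y)\ne\emptyset$. On this event, $\conv S$ is a facet of $\conv\eta$ and $x$ lies beyond it. Every other facet has a vertex $u\notin C(y)$. Let $\ell$ be an affine function defining that facet, with $\ell\ge0$ on $\eta$. If $\ell(x)\le0$, then $\ell$ vanishes where $[x,u]$ crosses $\conv S$. It then vanishes on $S\cup\{u\}$, which is impossible. So $x$ lies strictly beneath all other facets.

Inserting $x$ therefore glues a simplex onto one facet. This increases the volume by at least $c$, and it increases $f_j$ by $\binom dj-\ind{j=d-1}\ge1$. Thus $B(0,\varepsilon)\subset G$ when $c_1$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $f\ge0$, Theorem \ref{thm:hardy}(i) gives
\begin{equation}\label{kop}
\iint\kappa(x,x')f(x)f(x')\,dx\,dx'\lesssim\int\ind{V\ge3^{-d}}\,(Af)^2V^2\,dy\lesssim\int f^2\,dx .
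\end{equation}
Since $\kappa$ is symmetric and non-negative, this is condition (b). By the Cauchy--Schwarz inequality, Theorem \ref{thm:hardy}(i) and Lemma \ref{lem:wet},
\[
\int af\,dx=C_0\int\ind{V\ge3^{-d}}\,e^{-c_0V}Af\;V^2\,dy\lesssim\sqrt m\,\|f\|_2 .
\]
Thus $\int a^2\lesssim m$. Together with Lemmas \ref{lem:diff} and \ref{lem:nondeg}, this shows that Theorem \ref{thm:stein} applies with $b=b(d)$. In particular $\Var F\asymp m$.

The identity in the last display, with $f=1$, also gives $\int a\lesssim m$. By the Mecke formula, $\E f_0=\int_K\PP(x\notin\conv\eta)\,dx$. The integrand is at least $e^{-1}$ on the wet part, and it is at most $Ca(x)$ by \eqref{exposed} and \eqref{theta}. So $\E f_0\asymp m$.

It remains to estimate the error term. With $u_j:=2^j3^{-d}$, we have $a\le C_0\sum_{j\ge0}e^{-c_0u_j}n_{u_j}$. If $a(x)>T$, then $n_{u_j}(x)>c2^{-j}e^{c_0u_j}T$ for some $j$. Theorem \ref{thm:hardy}(ii) and Lemma \ref{lem:wet} give
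\[
|\{a>T\}|\lesssim T^{-q_d}\sum_{j\ge0}\big(2^je^{-c_0u_j}\big)^{q_d}u_j^2\,m\lesssim mT^{-q_d},
\]
which is \eqref{tail}. Using $\int a^2\lesssim m$ on $\{a\le1\}$ and \eqref{tail} on $\{a>1\}$, we get
\begin{equation}\label{lyap}
\frac1m\int a^2\min\Big(1,\frac a{\sqrt m}\Big)dx\lesssim\frac1{\sqrt m}+\frac1{\sqrt m}\int_1^{\sqrt m}T^{2-q_d}\,dT+\int_{\sqrt m}^\infty T^{1-q_d}\,dT .
\end{equation}
Now $q_3=4$ and $q_4=3$, while for $d\ge5$ we have $2<q_d<3$ and $1-q_d/2=-1/(d-2)$. In each case the right-hand side of \eqref{lyap} is at most $C\rho_d(m)$.
\end{proof}

\section{Proof of optimality}

We keep the notation of Sections \ref{sec:stein} and \ref{sec:upper}. By \eqref{lyap}, $\Lambda\lesssim\rho_d(m)$. We first show that the cone has many points with a large add-one cost. We then show that the second-order error $\mathcal E$ is too small to cancel their effect.

\begin{lemm}\label{lem:cone}(add-one costs in the cone)
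Let $d\ge3$ and $K=K_H$ with $H$ large. Then $m\asymp H^{d-2}$. If $x=(h,w)$ satisfies $1\le h\le H/6$ and $0<h-|w|\le1/H$, then
\[
\E D_x\Vol\gtrsim(H/h)^{(d-2)/2}.
\]
\end{lemm}

\begin{proof}
Given a unit vector $\omega\in\R^{d-1}$, we use the volume-preserving linear coordinates $(s,\ell,w_\perp)$, where $\ell:=s-\langle w,\omega\rangle$ and $w_\perp$ is the component of $w$ orthogonal to $\omega$. In these coordinates
\[
K_H=\{0\le s\le H,\ |w_\perp|^2\le\ell(2s-\ell)\},
\]
and the cap $\{\ell\le\tau/H\}$ has volume at most $C\tau^{d/2}$.

\smallskip
\noindent\textbf{Step 1.} Taking $\omega=w/|w|$ shows that all points $(s,w)\in K_H$ with $s-|w|\le c/H$ lie in the wet part. Hence $m\gtrsim H^{d-2}$.

For the upper bound, let $x=(h,w)\in\inte K_H$ and $\delta:=h-|w|$. The symmetric convex set $M:=\{u:|w+u|\le h,\ |w-u|\le h\}$ has volume at least $c\delta(\delta h)^{(d-2)/2}$. Consider the points
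\[
(1+\tau)x+(0,u/2),\qquad u\in M,\quad|\tau|\le\min\big(\tfrac12,(H-h)/h\big).
\]
They form a subset of $K_H$ which is symmetric about $x$, and any cap containing $x$ contains at least half of it. So if $x$ is in the wet part, then $\min(h,H-h)\,\delta^{d/2}h^{(d-2)/2}\lesssim1$. Consequently
\[
m\lesssim\int_0^Hh^{d-2}\,h^{-(d-2)/d}\min(h,H-h)^{-2/d}\,dh\lesssim H^{d-2}.
\]

\noindent\textbf{Step 2.} Let $x$ be as in the statement. Consider the points $z=(s,(s-\delta)\omega)$ with
\[
H/3\le s\le2H/5,\qquad8/H\le\delta\le9/H,\qquad\big|\omega-w/|w|\big|\le(Hh)^{-1/2}.
\]
They fill a set of volume at least $c(H/h)^{(d-2)/2}$. It suffices to show that each of them lies in $\conv(\eta\cup\{x\})\setminus\conv\eta$ with probability at least $c$.

In the coordinates given by $\omega$, we have $z=(s,\delta,0)$, $0\le\ell(x)\le2/H$ and $|w_\perp(x)|\le1$. The point $z':=2z-x$ therefore satisfies
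\[
H/2\le s(z')\le4H/5,\qquad14/H\le\ell(z')\le18/H,\qquad|w_\perp(z')|\le1 .
\]
Let $P$ be the cylinder centred at $z'$ with half-widths $H/10$ in $s$ and $1/H$ in $\ell$, and with radius $1$ in $w_\perp$. For $H\ge7$ it lies in $K_H$, and it misses the cap $\{\ell\le9/H\}$, which contains $z$. The cylinder is a volume-preserving affine image of a fixed one, and the cap has bounded volume. So with probability at least $c$, the cap misses $\eta$ and $z'\in\conv(\eta\cap P)$. On this event $z=(x+z')/2$ has the required property.
\end{proof}

\begin{lemm}\label{lem:small}(the second-order error)
In the setting of Theorem \ref{thm:main}, for all $T\ge1$,
\[
\mathcal E\lesssim Tm^{-1/2}+T^{-c}\Lambda .
\]
\end{lemm}

\begin{proof}
The pairs with $\min(a(x),a(x'))\le T$ contribute at most $(T/\sigma)\iint\kappa(x,x')\alpha(x)\alpha(x')\lesssim T/\sigma$. By \eqref{geomean} and \eqref{kop}, the other pairs contribute at most
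\begin{equation}\label{rest}
C\int\ind{V\ge3^{-d}}\,(Af)^2V^2\,dy,\qquad f:=\phi\,\ind{a>T}.
\end{equation}

Let $L=C(y)$ with $V(y)\ge3^{-d}$, and let $g$ be the centroid of $L$. Recall that $L-L\subset(d+1)(L-g)$. Suppose that $x\in g+(1-\delta)(L-g)$ with $0<\delta<1$. Then $K-x\supset\delta(L-g)$, so $x\in C(z)$ implies $\osc_L(z)\le(d+1)/\delta$. By \eqref{mahler} and the definition of $a$, we get $a(x)\lesssim\delta^{-d}$. Therefore $|L\cap\{a>T\}|\lesssim T^{-1/d}|L|$.

Fix $p\in(p_d,2)$. H\"older's inequality on $L$ now gives
\[
(Af(y))^2\lesssim T^{-(2-p)/d}\big(A(f^{2/p})(y)\big)^p .
\]
By Theorem \ref{thm:hardy}(i), the quantity \eqref{rest} is at most $CT^{-(2-p)/d}\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Only the lower bounds remain. In (i), $\tF$ takes values in a translate of $\sigma^{-1}\mathbb Z$. A gap of this lattice near the origin gives $\dK(\tF,N)\gtrsim1/\sigma$. The distance to the lattice, used as a test function, gives $\dW(\tF,N)\gtrsim1/\sigma$.

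In (ii) we may replace $f_0$ by $-f_0$, so let $F\in\{\Vol,-f_0\}$. Then $D_xF\ge-1$. By the Mecke formula, the expected number of vertices destroyed by $x$ equals $\E D_x\Vol$. So in both cases $\E D_xF\ge\E D_x\Vol-1$. Write $\rho:=\rho_d(m)$, and take $H$ so large that $\sigma\ge1$.

\smallskip
\noindent\textbf{Step 1.} Let $\varphi(t):=\E e^{it\tF}$ for $0\le t\le1$. By \eqref{cov},
\[
\varphi'(t)=i\iint\E\big[e^{it\tF}(e^{itD_x\tF}-1)U_{x,s}\big]\,ds\,dx .
\]
The variable $G=e^{it\tF}$ satisfies \eqref{hypG}, since $|D_xG|\le\min(2,|D_x\tF|)$. Apply Lemma \ref{lem:decouple} with $g(u)=e^{itu}-1$, and recall that $\iint\E[D_x\tF\,U_{x,s}]=1$. We obtain
\[
\varphi'(t)=-t\varphi(t)+i\varphi(t)\Psi(t)+O(\mathcal E),
\]
where
\[
\Psi(t):=\iint\E\big[(e^{itD_x\tF}-1-itD_x\tF)U_{x,s}\big]\,ds\,dx .
\]
We have $|\Psi(t)|\lesssim\Lambda\lesssim\rho$. The Wasserstein bound of Theorem \ref{thm:main} gives $e^{t^2/2}\varphi(t)=1+O(\rho)$. Integrating the derivative of $e^{t^2/2}\varphi(t)$, we find
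\begin{equation}\label{charf}
e^{t^2/2}\varphi(t)-1=i\int_0^t\Psi(\tau)\,d\tau+O(\mathcal E+\rho^2).
\end{equation}

\noindent\textbf{Step 2.} Let $\frac12\le t\le1$. The real part minus the imaginary part of the main term in \eqref{charf} equals $\iint\E[\psi_t(D_x\tF)U_{x,s}]\,ds\,dx$, where
\[
\psi_t(u):=\int_0^t(\tau u-\sin\tau u+1-\cos\tau u)\,d\tau\asymp\frac{u^2}{1+|u|}\qquad\text{for }u\ge-1 .
\]
Both $D_x\tF$ and $U_{x,s}$ are at least $-1/\sigma$. The functions $u^2/(1+|u|)$ and $\beta(u):=u_+^3/(1+u_+)$ are convex. We use Jensen's inequality twice, first conditionally on $\F_s$:
\begin{align*}
\E[\psi_t(D_x\tF)U_{x,s}]&\ge c\,\E\Big[\frac{(D_x\tF)^2}{1+|D_x\tF|}\,(U_{x,s})_+\Big]-\frac{C\alpha(x)^2}\sigma\\
&\ge c\,\E\beta(U_{x,s})-\frac{C\alpha(x)^2}\sigma\ \ge\ c\,\beta(\E D_x\tF)-\frac{C\alpha(x)^2}\sigma .
\end{align*}
The last term has integral $O(m^{-1/2})$.

Since $\sigma\asymp H^{(d-2)/2}$, the points $x=(h,w)$ of Lemma \ref{lem:cone} with $1\le h\le cH$ satisfy $\E D_x\tF\gtrsim h^{-(d-2)/2}$. At height $h$ they form a shell of $(d-1)$-volume at least $ch^{d-2}/H$. Hence
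\[
\int_K\beta(\E D_x\tF)\,dx\gtrsim\frac1H\int_1^{cH}h^{-(d-2)/2}\,dh .
\]
This is of order $H^{-1}\log H$ when $d=4$, and of order $H^{-1}$ when $d\ge5$. As $m\asymp H^{d-2}$, it is of order $\rho$ in both cases.

\smallskip
\noindent\textbf{Step 3.} Fix a smooth probability density $\zeta$ supported in $[\frac12,1]$, and put
\[
\xi(u):=\int\zeta(t)\,e^{t^2/2}(\cos tu-\sin tu)\,dt .
\]
This is a Schwartz function, so $\xi'$ is bounded and integrable. Therefore $\E\xi(\tF)-\E\xi(N)\lesssim\mathbf d(\tF,N)$ for both distances. On the other hand, \eqref{charf}, Step 2 and Lemma \ref{lem:small} give
\[
\E\xi(\tF)-\E\xi(N)\ge c\rho-C\big(Tm^{-1/2}+T^{-c}\rho+\rho^2\big),\qquad T\ge1 .
\]
For $d\ge4$ we have $\rho\to0$ and $\rho\sqrt m\to\infty$ as $H\to\infty$. Choosing first $T$ and then $H$ large, we conclude that $\mathbf d(\tF,N)\gtrsim\rho$.
\end{proof}

\end{document}
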